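\documentclass[reqno]{amsart}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\den}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Mahler exponents and bounded partial quotients]{Mahler exponents of numbers with bounded partial quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
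We show that boundedness of the partial quotients of a real number places no restriction on the finite values of finitely many of its Mahler exponents in degrees two and higher. Given real numbers $w_2\le\dots\le w_d$ with $w_n\ge n$, the badly approximable numbers $\xi$ with $w_n(\xi)=w_n$ for $2\le n\le d$, and with the least possible exponent in every higher degree, form a set of positive Hausdorff dimension. The continued fractions we construct alternate between random blocks and initial blocks of explicit algebraic numbers. Quantitative nondivergence, applied to the random blocks read in both directions, excludes all unwanted approximations.
\end{abstract}

\maketitle

\section*{Introduction}

This article is about how well a number which is badly approximable by rationals can be approximated in higher degrees. For a transcendental real number $\xi$ and $n\ge1$, Mahler \cite{Mah32} defined $w_n(\xi)$ as the supremum of the real numbers $w$ such that
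\[
0<|P(\xi)|\le H(P)^{-w}
\]
for infinitely many integer polynomials $P$ of degree at most $n$. Here $H(P)$ is the largest modulus of a coefficient of $P$. The definition and the box principle give
\begin{equation}\label{trivial}
n\le w_n(\xi)\le w_{n+1}(\xi).
\end{equation}
Sprind\v{z}uk \cite{Spr} proved that almost every $\xi$ has $w_n(\xi)=n$ for all $n$, and Bernik \cite{Ber} proved that a single exponent $w_n$ takes every value in $[n,\infty]$.

Prescribing several exponents at once is the Mahler part of the Main Problem in Bugeaud's book \cite[\S3.4]{BuBook}. Building on Schmidt's construction of $T$-numbers \cite{Sch}, R.~C.~Baker \cite{BakRC} showed that this can be done when the prescribed value of $w_n$ exceeds a certain cubic polynomial in $n$. Recently Li and Hong \cite{LH} found, for each $d\ge 2$, numbers with $w_n(\xi)=n$ for $n<d$ and $w_d(\xi)=\infty$. We refer to \cite{BuSurvey} for a survey.

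Let $\Bad$ be the set of irrational numbers with bounded partial quotients. Its elements satisfy $w_1(\xi)=1$. For the natural measure on the continued fractions with a given finite set of digits, almost every $\xi$ has $w_n(\xi)=n$ for all $n$, by a theorem of Kleinbock, Lindenstrauss and Weiss \cite{KLW}. Beresnevich \cite{Bere} even found numbers which are badly approximable in any finite set of degrees simultaneously. Large exponents on $\Bad$ have been obtained from quasi-periodic continued fractions, which go back to Maillet and which are very close to quadratic irrationals. In this way Bugeaud \cite{Bu12} proved the following.

\begin{thm}[Bugeaud]
For every real $w\ge3$ there is $\xi\in\Bad$ with $w_2(\xi)=w$.
\end{thm}

That method depends on the periodicity of quadratic continued fractions. No real algebraic number of degree three or more is known to have bounded partial quotients, and it is expected that none does. One is therefore led to restrict the Main Problem to $\Bad$.

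\begin{center}
\textit{Which values can $(w_2(\xi),\dots,w_d(\xi))$ take when $\xi$ has bounded partial quotients?}
\end{center}

Our main result answers this for finite values and for every $d$: the only constraints are \eqref{trivial}.

\begin{thm}\label{main}
Let $d\ge2$ and let $w_2\le\dots\le w_d$ be real numbers with $w_n\ge n$. Put $w_n=\max\{n,w_d\}$ for $n>d$. Then there is an integer $A$ such that the transcendental numbers $\xi\in(0,1)$ which have all partial quotients at most $A$ and satisfy
\[
w_n(\xi)=w_n\qquad\text{for every } n\ge2
\]
form a set of positive Hausdorff dimension.
\end{thm}

\begin{cor}\label{jump}
For every $d\ge2$ and every real $w\ge d$ there is $\xi\in\Bad$ with $w_n(\xi)=n$ for $n<d$ and $w_d(\xi)=w$.
\end{cor}

\subsection{Remarks}
\begin{enumerate}
\item To our knowledge Corollary \ref{jump} is new for every $d\ge3$. Theorem \ref{main} needs no growth condition like the one in \cite{BakRC}, and it allows $w_n=n$ and $w_n=w_{n+1}$.
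\item The bound $A$ depends on $w_2,\dots,w_d$. We do not decide whether $\Bad$ contains $T$-numbers, or numbers with $w_{n-1}(\xi)<w_n(\xi)=\infty$ for some $n\ge3$; see Remark \ref{last}. Nor do we prescribe Koksma's exponents.
\item Periodic continued fractions are replaced by the numbers of Proposition \ref{alg}. For any $n\ge3$ and $L\ge1$ it gives infinitely many algebraic numbers of degree $n$ whose partial quotients are bounded in terms of $n$ and $L$ alone, for as long as the denominators of the convergents stay below the $L$th power of the height. Its proof uses Pad\'e approximation to binomial functions, as in Mahler \cite{Mah31} and A.~Baker \cite{BakA}. It also removes large partial quotients by a rational change of variable built from Fibonacci numbers. For quadratic irrationals, devices of that kind appear in the work of Wilson \cite{Wil}, McMullen \cite{McM} and Mercat \cite{Mer}.
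\item The plan of approaching selected algebraic numbers at a prescribed rate while avoiding all others is that of \cite{Sch,BakRC}. For the avoidance we use the quantitative nondivergence of Kleinbock and Margulis \cite{KM}, in the form for fractal measures from \cite{KLW,Kl}. It was applied to systems involving all derivatives of a polynomial by Beresnevich, Bernik and G\"otze \cite{BBG}. Here it is applied in two variables, one for the future of a continued fraction and one for its past.
\end{enumerate}

\section{Preliminaries}

We write $a\ll b$ if $a\le Cb$ for a constant $C>0$, and $a\asymp b$ if $a\ll b\ll a$. Let $\cP_m$ be the space of real polynomials of degree at most $m$, with the Euclidean norm $\|\cdot\|$ of the coefficient vector, and let $\cP_m(\Z)$ be its lattice of integer polynomials. The exponents $w_n(\xi)$ do not change if $H(P)$ is replaced by $\|P\|$. For a discrete subgroup $\Gamma$ of a Euclidean space, $\det\Gamma$ is the covolume of $\Gamma$ in its real span $\Gamma_\R$, and $\det\{0\}=1$. A subgroup $\Gamma\subset\Z^k$ has $\det\Gamma\ge1$. It is \emph{primitive} if $\Gamma=\Gamma_\R\cap\Z^k$.

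\subsection{Continued fractions}
A \emph{word} is a finite sequence $u=a_1\dots a_r$ of positive integers, and $\bar u=a_r\dots a_1$ is its reversal. Let $p_i/q_i$ be the convergents of $[0;a_1,\dots,a_r]$. Put
\[
g_u(x)=\frac{p_r+p_{r-1}x}{q_r+q_{r-1}x},\qquad I_u=g_u([0,1]),\qquad \den u=q_r,\qquad \tau_u=\frac{q_{r-1}}{q_r}.
\]
For the empty word, $g_u$ is the identity and $\den u=1$. An irrational number of $[0,1]$ lies in $I_u$ exactly when its continued fraction begins with $u$. We use the classical facts
\[
g_{uv}=g_u\circ g_v,\qquad \den u\den v\le\den{uv}\le2\den u\den v,\qquad \den{\bar u}=\den u,\qquad \tau_u=g_{\bar u}(0),
\]
and $(2\den u)^{-2}\le|g_u'|\le\den u^{-2}$ on $[0,1]$.

Let $E\subset[0,1]$ be the Cantor set of numbers with all partial quotients in $\{1,2\}$, and let $s>0$ be its Hausdorff dimension. The normalized $s$-dimensional Hausdorff measure $\mu$ on $E$ satisfies
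\begin{equation}\label{regular}
\mu\big((x-r,x+r)\big)\asymp r^s,\qquad \mu(I_u)\asymp\den u^{-2s}
\end{equation}
for $x\in E$, $0<r\le1$, and all words $u$ in the letters $1,2$; see \cite[Chapter 5]{Fal}.

\begin{defn}[Random blocks]
For $X>1$, let $\cW(X)$ be the set of words $u$ in the letters $1,2$ with $X\le\den u<3X$, equipped with the uniform probability measure.
\end{defn}

\begin{lem}\label{random}
Let $u\in\cW(X)$ and $u'\in\cW(X')$ be independent random words. For Borel sets $J\subset\R$ and $\Omega\subset\R^2$ we have, with absolute constants,
\[
\Prob(I_u\subset J)\ll\mu(J),\qquad \Prob(I_{\bar u}\times I_{u'}\subset \Omega)\ll(\mu\times\mu)(\Omega).
\]
\end{lem}

\begin{proof}
The denominators of the convergents of a point of $E$ satisfy $q_{i+1}\le3q_i$ and $q_{i+2}\ge2q_i$. Hence each point of $E$ lies in at least one and at most four of the intervals $I_u$, $u\in\cW(X)$. By \eqref{regular} it follows that $\#\cW(X)\asymp X^{2s}$, so each word $u$ has probability $\asymp\mu(I_u)$. Summing over the words concerned gives both estimates, since reversal permutes $\cW(X)$.
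\end{proof}

\subsection{Polynomials}
In this subsection the implied constants depend only on the degrees. We recall four standard facts; for the first three see the appendices of \cite{BuBook}.
\begin{enumerate}
\item (Gelfond). $\|FG\|\asymp\|F\|\,\|G\|$.
\item (Minkowski). A subgroup $\Gamma\subset\cP_m(\Z)$ of rank $k$ contains linearly independent $F_1,\dots,F_k$ with $\|F_1\|\cdots\|F_k\|\ll\det\Gamma$.
\item (Liouville). If $\gamma$ has degree $n$ and minimal polynomial $P$ over $\Z$, and if $F\in\cP_m(\Z)$ does not vanish at $\gamma$, then $|F(\gamma)|\gg\|F\|^{1-n}\|P\|^{-m}$.
\item (Equivalence of norms). If $I\subset[0,1]$ is a closed interval, $\gamma\in I$ and $0\ne F\in\cP_m$, then
\begin{equation}\label{norms}
\max_I|F|\asymp\max_{j\ge0}|I|^j|F^{(j)}(\gamma)|\gg|I|^{\deg F}\|F\|.
\end{equation}
\end{enumerate}

A word $u$ acts on $\cP_m$ by
\[
G^u(x)=\den u^m(1+\tau_ux)^m\,G(g_u(x)).
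\]
The matrix of $g_u$ lies in $\mathrm{GL}_2(\Z)$ and has entries at most $\den u$. Therefore $G\mapsto G^u$ is an automorphism of $\cP_m(\Z)$, and
\begin{equation}\label{action}
\den u^{-m}\|G\|\ll\|G^u\|\ll\den u^m\|G\|,\qquad |G^u(x)|\asymp\den u^m|G(g_u(x))|\quad(0\le x\le1).
\end{equation}
More precise information about $G^u$ comes from the reversed word. For $F\in\cP_m$ put $F^*(y)=y^mF(1/y)$ and
\[
\ell_i(\tau,F)=(F^*)^{(i)}(-\tau)\qquad(0\le i\le m).
\]

\begin{lem}\label{past}
For $G\in\cP_m$, $\tau\in I_{\bar u}$ and $0\le i\le m$ we have $|\ell_i(\tau,G^u)|\ll\den u^{2i-m}\|G\|$.
\end{lem}

\begin{proof}
Write $q=\den u$, so that $g_u(x)=g_u(0)\pm q^{-2}x/(1+\tau_ux)$. Taylor's formula for $G$ at $g_u(0)$ gives
\[
G^u(x)=\sum_{j=0}^m c_j\,q^{2j-m}x^{m-j}(1+\tau_ux)^j,\qquad |c_j|\ll\|G\|.
\]
Thus $(G^u)^*(y)=\sum_jc_jq^{2j-m}(y+\tau_u)^j$. Differentiate $i$ times at $y=-\tau$ and use $|\tau-\tau_u|\le|I_{\bar u}|\le q^{-2}$.
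\end{proof}

\subsection{Quantitative nondivergence}
Give $\R^2$ the supremum norm, and let $\nu$ be a finite Borel measure on it. All balls in this paragraph are centred in the support of $\nu$, and $\|f\|_{\nu,B}$ is the supremum of $|f|$ on $B\cap\operatorname{supp}\nu$. The measure is \emph{$D$-Federer} if $\nu(3B)\le D\nu(B)$ for all balls $B$. A function $f$ is \emph{$(C,\beta)$-good} if
\[
\nu\{z\in B:|f(z)|<\varepsilon\|f\|_{\nu,B}\}\le C\varepsilon^\beta\nu(B)
\]
for all balls $B$ and all $\varepsilon>0$. The following is a special case of \cite[Theorem 2.2]{Kl}.

\begin{thm}\label{QND}
Let $\nu$ be $D$-Federer, let $B$ be a ball centred in its support, let $0<\rho\le1$, and let $\Psi:\R^2\to\mathrm{GL}_k(\R)$ be continuous. Suppose that for every nonzero subgroup $\Delta\subset\Z^k$ the function $f(z)=\det(\Psi(z)\Delta)$ is $(C,\beta)$-good and satisfies $\|f\|_{\nu,B}\ge\rho$. Then for $0<\varepsilon\le\rho$,
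\[
\nu\{z\in B:\|\Psi(z)a\|<\varepsilon\text{ for some }a\in\Z^k\setminus\{0\}\}\ll_{k,C,D,\beta}(\varepsilon/\rho)^\beta\nu(B).
\]
\end{thm}

\begin{cor}\label{QND2}
Let $\Phi(\tau,x):\R^k\to\R^{k+1}$ be linear maps whose matrix entries are polynomials in $(\tau,x)$ of degree at most $e$, and whose first $k$ rows form an invertible matrix for all $(\tau,x)$. Suppose that
\[
\max_{(\tau,x)\in[0,1]^2}\det(\Phi(\tau,x)\Gamma)\ge\rho>0
\]
for every nonzero primitive $\Gamma\subset\Z^k$. Then, for some $\beta=\beta(k,e)>0$ and all $\varepsilon>0$,
\[
(\mu\times\mu)\{(\tau,x):\|\Phi(\tau,x)a\|<\varepsilon\text{ for some }a\in\Z^k\setminus\{0\}\}\ll_{k,e,\rho}\varepsilon^\beta.
\]
\end{cor}

\begin{proof}
The measure $\nu=\mu\times\mu$ is Federer by \eqref{regular}. We check that polynomials of degree at most $b$ are good, with constants depending only on $b$. Let $J$ be an interval centred in $E$ and let $f$ be such a polynomial in one variable. By a rescaled form of \eqref{norms}, the subset of $J$ where $|f|<\varepsilon\sup_J|f|$ consists of $O_b(1)$ intervals of length $\ll_b\varepsilon^{1/b}|J|$. If $|J|\le4$, its measure is therefore $\ll_b\varepsilon^{s/b}\mu(J)$.

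Now let $f$ have two variables, and let the maximum $M$ of $|f|$ on a closed square $J\times J'$ be attained at $(\tau_0,x_0)$. If $|f(\tau,x)|<\varepsilon M$, then either $|f(\tau,x_0)|<\sqrt\varepsilon M$ or $|f(\tau,x)|<\sqrt\varepsilon\sup_{J'}|f(\tau,\cdot)|$. Fubini's theorem gives the required inequality, with exponent $s/(2b)$, on balls of radius at most $2$. Larger balls contain $E\times E$ and give the same inequality as a ball of radius $2$.

Let $\Psi$ be the square matrix obtained from $\Phi$ by adjoining the column $(0,\dots,0,T)^t$. This column is never in the image of $\Phi$. By compactness we may take $T$ so large that its distance from that image is at least $1$ on $[0,1]^2$. For every subgroup $\Delta\subset\Z^{k+1}$ we then have $\det(\Psi\Delta)\ge\det(\Phi(\Delta\cap\Z^k))$ on $[0,1]^2$. So the maximum of $\det(\Psi\Delta)$ there is at least $\min\{1,\rho\}$.

The square of $\det(\Psi\Delta)$ is a polynomial of bounded degree. Hence $\det(\Psi\Delta)$ is good. Its maxima on $[0,1]^2$ and on $E\times E$ are comparable, because both define norms on polynomials of bounded degree. Apply Theorem \ref{QND} to a ball of radius $2$. For $\varepsilon$ outside the range of that theorem the asserted bound is trivial.
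\end{proof}

\subsection{Algebraic numbers with many bounded partial quotients}
Fix integers $n\ge2$ and $K\ge1$. In this subsection the implied constants depend only on $n$ and $K$. Put
\[
\Theta(z)=\Big(\frac{1+z}{1-z}\Big)^{1/n}\in\Q[[z]],\qquad Y(t)=\frac{\Theta(1/t)-1}{\Theta(1/t)+1}\in t^{-1}\Q[[t^{-1}]].
\]
The series $Y$ converges for large $t$. It is odd, because $\Theta(-z)=1/\Theta(z)$.

\begin{defn}
Let $f_0=0$, $f_1=1$, $f_2=1,\dots$ be the Fibonacci numbers. For $N=f_{12j+4}$ and $p=f_{12j+3}$, put
\[
\theta=\Theta(1/N),\qquad \gamma=\frac{p+Y(N)}N=\frac{(p+1)\theta+p-1}{N(\theta+1)}.
\]
\end{defn}

From now on $N$ always denotes one of the numbers $f_{12j+4}$. The Fibonacci sequence has period $12$ modulo $8$, so $N\equiv3\pmod 8$. Since $p/N=[0;1,\dots,1]$, the distance from $ap/N$ to $\Z$ is at least $1/(4|a|)$ for $0<|a|<N$. Consequently
\begin{equation}\label{fib}
\max\{1,|a|\}\max\{1,|c|\}\ge N/4\qquad\text{if }(a,c)\in\Z^2\setminus\{0\}\text{ and }c\equiv-pa\pmod N.
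\end{equation}

\begin{prop}\label{alg}
For all sufficiently large $N$ the following hold.
\begin{enumerate}
\item The number $\gamma$ lies in $(0,1)$ and has degree $n$. Its minimal polynomial $P$ over $\Z$ satisfies $\|P\|\ll N^{n+1}$.
\item There is a word $v$, all of whose letters are $\ll1$, such that $\gamma\in I_v$ and $\den v\asymp N^K$.
\item If $1\le m<n$, $G\in\cP_m(\Z)$ and $0<\|G\|\le N^{2K}$, then $|G(\gamma)|\gg N^{-m^2-3m}\|G\|^{-m}$.
\end{enumerate}
\end{prop}

We need a classical zero estimate.

\begin{lem}\label{zero}
Let $m<n$, and let $A_0,\dots,A_m$ be real polynomials of degree less than $k$, not all zero. Then $\sum_iA_i(z)\Theta(z)^i$ vanishes at $z=0$ to order less than $(m+1)k$.
\end{lem}

\begin{proof}
Substitute $z=(e^t-1)/(e^t+1)$, so that $\Theta=e^{t/n}$, and multiply by $(e^t+1)^{k-1}$. The result is a nontrivial linear combination of the functions $e^{(j+i/n)t}$ with $0\le j<k$ and $0\le i\le m$. These $(m+1)k$ exponents are distinct. By Vandermonde's determinant the derivatives of orders less than $(m+1)k$ cannot all vanish at $t=0$.
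\end{proof}

\begin{proof}[Proof of Proposition \ref{alg}]
(1) We have $\gamma\to(\sqrt5-1)/2$ as $N\to\infty$. The number $\theta$ is a root of $\frac{N-1}2x^n-\frac{N+1}2$, which is an Eisenstein polynomial at $2$. So $\theta$ and $\gamma$ have degree $n$. The nonzero polynomial
\[
(N-1)(1+Nx-p)^n-(N+1)(1-Nx+p)^n
\]
vanishes at $\gamma$. It is therefore an integer multiple of $P$, which gives the bound for $\|P\|$.

\smallskip
(2) We first observe the following.
\begin{equation}\label{normal}
\text{If $S,T$ are polynomials, $\deg T\le k$ and $TY-S=O(t^{-k-2})$, then $S=T=0$.}
\end{equation}
Indeed, $\deg S\le k$ as well. Putting $t=1/z$ and multiplying by $z^k(\Theta+1)$, we find
\[
z^k(T-S)(1/z)\,\Theta(z)-z^k(T+S)(1/z)=O(z^{2k+2}),
\]
and Lemma \ref{zero} gives $T-S=T+S=0$.

For $k\ge0$, solving $k$ linear equations in $k+1$ unknowns gives $S_k,T_k\in\Z[t]$ with $T_k\ne0$, $\deg T_k\le k$ and
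\[
T_kY-S_k=O(t^{-k-1}).
\]
By \eqref{normal}, the coefficient of $t^{-k-1}$ here is nonzero, the pair $(S_k,T_k)$ is unique up to a scalar, and $\deg T_k=k$. Since $Y$ is odd, $(-S_k(-t),T_k(-t))$ is another such pair. Hence $T_k$ has the parity of $k$, and $S_k$ has the opposite parity. Put also $T_{-1}=0$ and $S_{-1}=1$. For $k\ge-1$ the polynomial
\[
\Delta_k=T_kS_{k+1}-T_{k+1}S_k=T_{k+1}(T_kY-S_k)-T_k(T_{k+1}Y-S_{k+1})
\]
has a finite nonzero limit at infinity, so it is a nonzero constant.

We claim that there is $\sigma=\sigma(n,K)\in(0,1)$ such that, for large $N$,
\begin{equation}\label{bad}
a|a\gamma-b|\ge\sigma^2\qquad\text{for all integers $a,b$ with }1\le a\le N^K.
\end{equation}
Let $N>1/\sigma$ and suppose that \eqref{bad} fails for $a,b$. The implied constants below do not depend on $\sigma$. Write $a=N^{k+1}\omega$ with $\sigma\le\omega<\sigma N$, so that $-1\le k<K$. Put $c=bN-ap$. Then
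\[
c\equiv-pa\pmod N,\qquad |aY(N)-c|<\sigma^2N^{-k}/\omega.
\]
For $j=k,k+1$ consider the integers
\[
x_j=aS_j(N)-cT_j(N)=T_j(N)\big(aY(N)-c\big)-a\big(T_j(N)Y(N)-S_j(N)\big).
\]
They are not both zero, because $a\Delta_k\ne0$. They satisfy
\[
|x_k|\ll\frac{\sigma^2}\omega+\omega\ll\omega,\qquad |x_{k+1}|\ll\frac{\sigma^2N}\omega+\frac\omega N\ll\frac{\sigma^2N}\omega,
\]
and hence
\begin{equation}\label{small}
\max\{1,|x_k|\}\max\{1,|x_{k+1}|\}\ll\max\{1,\omega,\sigma^2N/\omega,\sigma^2N\}\le\sigma N.
\end{equation}
Let $e$ be the even and $o$ the odd element of $\{k,k+1\}$. By parity $S_e(0)=T_o(0)=0$, so $T_e(0)S_o(0)=\pm\Delta_k\ne0$. The nonzero integer vector
\[
(a',c')=\big(T_e(0)x_o,\,-S_o(0)x_e\big)
\]
is congruent to $T_e(0)S_o(0)\cdot(a,c)$ modulo $N$. Thus $c'\equiv-pa'\pmod N$, and \eqref{fib} and \eqref{small} give $N\ll\sigma N$. This is false for small $\sigma$, which proves \eqref{bad}.

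Write $\gamma=[0;a_1,a_2,\dots]$, with convergents $p_i/q_i$, and let $r$ be the least index with $q_r\ge N^K$. For $0\le i<r$, \eqref{bad} gives
\[
\sigma^2\le q_i|q_i\gamma-p_i|<q_i/q_{i+1}\le1/a_{i+1}.
\]
So $v=a_1\dots a_r$ has the required properties.

\smallskip
(3) The polynomial
\[
F(x)=N^m(x+1)^m\,G\Big(\frac{(p+1)x+p-1}{N(x+1)}\Big)
\]
is a nonzero element of $\cP_m(\Z)$ with $\|F\|\ll N^m\|G\|$ and $|F(\theta)|\ll N^m|G(\gamma)|$. It therefore suffices to prove that $|F(\theta)|\gg N^{-2m}\|F\|^{-m}$. Define $k$ by $N^{k-2}<\|F\|\le N^{k-1}$. For large $N$ we have $1\le k\le2K+n+1$.

For $0\le i\le m$, counting coefficients gives $A_{i0},\dots,A_{im}\in\Z[z]$, not all zero, such that
\[
\deg A_{ii}\le k,\qquad \deg A_{ij}<k\quad(j\ne i),\qquad \sum_jA_{ij}(z)\Theta(z)^j=O(z^{(m+1)k}).
\]
Lemma \ref{zero} forces $\deg A_{ii}=k$. Hence $\det(A_{ij})$ has degree exactly $(m+1)k$, and it does not vanish at $1/N$ for large $N$. The polynomials $L_i(x)=N^k\sum_jA_{ij}(1/N)x^j$ are thus linearly independent elements of $\cP_m(\Z)$, with
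\[
\|L_i\|\ll N^k,\qquad |L_i(\theta)|\ll N^{-mk}.
\]
Some $m$ of them form a basis of $\cP_m$ together with $F$. The determinant of their coefficients is a nonzero integer. It does not change if the column of constant terms is replaced by the column of values at $\theta$. Expanding along that column gives
\[
1\ll|F(\theta)|N^{mk}+\|F\|N^{-k}\le|F(\theta)|N^{mk}+N^{-1}.
\]
For large $N$ we conclude that $|F(\theta)|\gg N^{-mk}\ge N^{-2m}\|F\|^{-m}$.
\end{proof}

\section{Proof of main result}

\begin{proof}[Proof of Theorem \ref{main}]
The implied constants may now depend on $d,w_2,\dots,w_d$, on the degree $m$ under consideration, and on $\varepsilon$ where it occurs. They depend on nothing else.

\medskip
\noindent\textbf{Constructing the algebraic blocks}:\\
For $2\le n\le d$ put
\[
B=2n(w_n-1)+1,\qquad C=(n+1)(w_n+1),\qquad K=\big\lceil n^2B^2(C+n+1)\big\rceil.
\]
For large $N$ let $\gamma$, $P$ and $v$ be given by Proposition \ref{alg}, and put
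\[
\delta=N^{-2K}\asymp|I_v|,\qquad h=\|P\|\ll N^{n+1},\qquad M=\max_{I_v}|P|.
\]
The word $v$ will be preceded by a random word from $\cW(X)$, where $X$ is defined by
\begin{equation}\label{defX}
M\,h^{w_n}X^{n(w_n-1)}=1.
\end{equation}
Since $P$ vanishes at $\gamma\in I_v$, we have $M\ll h\delta$. As $K>C$, for large $N$ this gives
\begin{equation}\label{bigX}
X^{n(w_n-1)}\gg\delta^{-1}N^{-C}\qquad\text{and}\qquad X^{n(w_n-1)}\ge N^K.
\end{equation}
We only use values of $N$ for which Proposition \ref{alg} and \eqref{bigX} hold. Note that $X\to\infty$ with $N$.

\medskip
\noindent\textbf{Constructing $\xi$}:\\
Let $(n_l)_{l\ge1}$ run periodically through $2,\dots,d$, and put $R_1=2$. Given $R_l$, apply the preceding construction with $n=n_l$, and with $N$ so large that $X\ge R_l^{l^2}$. Denote the resulting objects by $P_l,v_l,h_l,M_l,X_l$, and put $R_{l+1}=12R_lX_l\den{v_l}$.

Choose independent random words $u_l\in\cW(X_l)$. Define
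\[
\xi_l=[0;u_l\,v_l\,u_{l+1}\,v_{l+1}\dots],\qquad \xi=\xi_1,\qquad U_l=u_1v_1\dots u_{l-1}v_{l-1}.
\]
Then $\xi=g_{U_l}(\xi_l)$, and the following hold for every choice of the words $u_l$.
\begin{enumerate}[label=\textbf{P.\arabic*}]
\item\label{p1} The partial quotients of $\xi$ are at most some $A=A(w_2,\dots,w_d)$.
\item\label{p2} $\den{U_l}\le R_l$ and $X_l\ge R_l^{l^2}$.
\item\label{p3} $R_{l+1}\ll X_l^L$, where $L=2+dw_d$.
\end{enumerate}
Here \ref{p1} holds because only finitely many pairs $(n,K)$ occur, \ref{p2} follows by induction, and \ref{p3} follows from $\den v\ll N^K$ and \eqref{bigX}. We shall show that $\xi$ has the required exponents almost surely.

In Steps 1 and 2 we consider a single algebraic block and omit the index $l$. We fix $m\ge2$ and write $w=w_m$, so that $w\ge m$.

\medskip
\noindent\textbf{Step 1}: Let $\Gamma\subset\cP_m(\Z)$ be a primitive subgroup of rank $k\ge1$. Put
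\[
c=m+1-k,\qquad D=\det\Gamma,\qquad \lambda=\max\{|F(\eta)|:F\in\Gamma_\R,\ \|F\|=1,\ \eta\in I_v\}.
\]
Claim: We have
\begin{equation}\label{key}
\Lambda:=\lambda\,D^{(w+1)/k}X^{c(w-1)}\gg1.
\end{equation}

The space $\Gamma_\R$ has codimension $c$, so it contains a nonzero polynomial of degree at most $c$. By \eqref{norms},
\begin{equation}\label{crude}
\lambda\gg\delta^c.
\end{equation}
This proves \eqref{key} if $c=0$. It also proves \eqref{key} if $w\ge B$, since then $X^{w-1}\ge\delta^{-1}$ by \eqref{bigX}. We may therefore assume that $1\le c\le m$ and $m\le w<B$. There are three cases.

\smallskip
\emph{Case 1: $m<n$.} By Minkowski's theorem there is a nonzero $G\in\Gamma$ with $\|G\|\ll D^{1/k}$. Hence $\Lambda\gg\lambda\|G\|^{m+1}X$. If $\|G\|>\delta^{-1}$, then \eqref{crude} gives \eqref{key}. Otherwise Proposition \ref{alg}(3) applies and gives
\[
\lambda\|G\|^{m+1}\ge|G(\gamma)|\,\|G\|^m\gg N^{-n^2-3n}.
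\]
Since $X\ge N^{K/B}\ge N^{n^2+3n}$ by \eqref{bigX}, we again obtain \eqref{key}.

\smallskip
\emph{Case 2: $m\ge n$ and $\Gamma=P^j\cP_{m-jn}(\Z)$ for some $j\ge1$.} Here $c=jn$. By Gelfond's inequality every nonzero element of $\Gamma$ has norm $\gg h^j$, so $D\gg h^{jk}$. Taking $F=P^j/\|P^j\|$ shows that $\lambda\gg(M/h)^j$. Since $w\ge w_n$, \eqref{defX} gives
\[
\Lambda\gg\big(Mh^wX^{n(w-1)}\big)^j\ge1.
\]

\smallskip
\emph{Case 3: $m\ge n$ and $\Gamma$ is not as in Case 2.} Choose linearly independent $F_1,\dots,F_k\in\Gamma$ with $\prod_i\|F_i\|\ll D$. Let $j_i\ge0$ be the order of vanishing of $F_i$ at $\gamma$, numbered so that $j_1\le\dots\le j_k$. The polynomials $F_i,\dots,F_k$ lie in the space $P^{j_i}\cP_{m-nj_i}$. Comparing dimensions gives
\begin{equation}\label{orders}
nj_i\le c+i-1.
\end{equation}
If $nj_1=c$, then $\Gamma_\R=P^{j_1}\cP_{m-c}$. As $\Gamma$ is primitive, Gauss's lemma would then put us in Case 2. Therefore $nj_1\le c-1$.

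Apply \eqref{norms} to $F_i$, and Liouville's inequality to its derivative of order $j_i$. We get
\[
\lambda\|F_i\|\ge\max_{I_v}|F_i|\gg\delta^{j_i}|F_i^{(j_i)}(\gamma)|\gg\delta^{j_i}\|F_i\|^{1-n}h^{-m}.
\]
With $Z=\delta^{c/n}/\lambda$, this reads
\begin{equation}\label{minima}
\|F_i\|^n\gg h^{-m}Z\,\delta^{j_i-c/n}.
\end{equation}
Let $r=\min\{k,n\}$. The $n$ integers $\lfloor(c+i-1)/n\rfloor$, $1\le i\le n$, are non-decreasing and have sum $c$. So \eqref{orders} gives $j_1+\dots+j_r\le rc/n$. Multiply \eqref{minima} over $i\le r$, and recall that $\|F_i\|\ge1$ for all $i$. Since $n/r=\max\{k,n\}/k\le m/k$, we obtain the first of the inequalities
\begin{equation}\label{two}
D^{m/k}\gg h^{-m}Z,\qquad D^n\gg h^{-m}Z\,\delta^{-1/n}.
\end{equation}
The second follows from \eqref{minima} with $i=1$.

If $D\ge\delta^{-1/(2n^2)}$, the first inequality of \eqref{two} gives
\[
D^{(m+1)/k}/Z\gg h^{-m}D^{1/k}\ge h^{-m}\delta^{-1/(2n^2m)}.
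\]
If $D<\delta^{-1/(2n^2)}$, the second gives
\[
D^{(m+1)/k}/Z\ge1/Z\gg h^{-m}\delta^{-1/(2n)}\ge h^{-m}\delta^{-1/(2n^2m)}.
\]
Finally, $w\ge w_n$ and \eqref{bigX} give $X^{c(w-1)}\gg\delta^{-c/n}N^{-Cm}$. Thus in both cases
\[
\Lambda\gg N^{-Cm}D^{(m+1)/k}/Z\gg N^{K/(n^2m)-m(C+n+1)}\ge1,
\]
because $m<B$. This proves the claim.

\medskip
\noindent\textbf{Step 2}: For $Q\ge1$ define $\Phi(\tau,x):\cP_m\to\R^{m+2}$ by
\[
\Phi(\tau,x)F=\Big(\big(Q^{-1}X^{m-2i}\ell_i(\tau,F)\big)_{0\le i\le m},\ \ Q^wX^{-m}(1+\tau_vx)^mF(g_v(x))\Big).
\]
For $\varepsilon>0$ let $\Omega(Q,\varepsilon)$ be the set of $(\tau,x)$ such that $\|\Phi(\tau,x)F\|<Q^{-\varepsilon/2}$ for some nonzero $F\in\cP_m(\Z)$.

\noindent Claim: There is $\beta=\beta(m)>0$ such that
\begin{equation}\label{measure}
(\mu\times\mu)(\Omega(Q,\varepsilon))\ll Q^{-\beta\varepsilon/2}.
\end{equation}

The entries of $\Phi$ are polynomials of degree at most $m$, and its first $m+1$ rows form an invertible matrix. By Corollary \ref{QND2} it suffices to show, for every $\Gamma$ as in Step 1, that
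\[
V:=\max_{(\tau,x)\in[0,1]^2}\det(\Phi(\tau,x)\Gamma)\gg1.
\]
If $e_1,\dots,e_j\in\cP_m$ are orthonormal, the Wronskian of $e_1^*,\dots,e_j^*$ is a nonzero polynomial. The set of orthonormal $j$-tuples is compact, so
\begin{equation}\label{wronskian}
\max_{0\le\tau\le1}\big|\det\big(\ell_{i-1}(\tau,e_{i'})\big)_{1\le i,i'\le j}\big|\gg1.
\end{equation}
For $j=0$ the determinant is taken to be $1$.

Let $\eta=g_v(x)$ be a point at which the maximum defining $\lambda$ is attained. Choose an orthonormal basis $e_1,\dots,e_k$ of $\Gamma_\R$ with $e_1(\eta)=\dots=e_{k-1}(\eta)=0$ and $e_k(\eta)=\lambda$. The covolume $\det(\Phi\Gamma)$ is at least $D$ times the modulus of any $k\times k$ minor of the matrix with columns $\Phi e_1,\dots,\Phi e_k$. We use two minors: the one formed by the first $k$ rows, and the one formed by the first $k-1$ rows and the last row. Note that
\[
\sum_{i=0}^{k-1}(m-2i)=kc,\qquad \sum_{i=0}^{k-2}(m-2i)-m=(k-2)c.
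\]
Put $a=D^{1/k}X^c/Q$. By \eqref{wronskian} with $j=k$ and with $j=k-1$, the two minors give
\[
V\gg DQ^{-k}X^{kc}=a^k,\qquad V\gg D\lambda\,Q^{w+1-k}X^{(k-2)c}=a^{-(w+1-k)}\Lambda.
\]
If $a\ge1$, the first bound gives $V\gg1$. If $a<1$, the second does, by \eqref{key} and $k\le w+1$. This proves \eqref{measure}.

\medskip
\noindent\textbf{Step 3}: We show that $w_m(\xi)\le w_m$ almost surely, for each $m\ge2$.

Keep the notation $w=w_m$ and fix $0<\varepsilon<1/2$. For $Q$ a power of $2$, let $\mathcal E(Q)$ be the event that some nonzero $G_0\in\cP_m(\Z)$ satisfies
\[
\|G_0\|\le Q^{1-2\varepsilon},\qquad |G_0(\xi)|\le Q^{-w-2\varepsilon}.
\]
Let $Q$ be large, and define $l$ by $R_l^l\le Q<R_{l+1}^{l+1}$. Then $l\to\infty$ with $Q$, and \ref{p2} gives
\begin{equation}\label{range}
\den{U_l}\le Q^{1/l},\qquad X_{l+1}^2\ge Q^{w+1}.
\end{equation}
Suppose that $\mathcal E(Q)$ occurs, and put $G=G_0^{U_l}$. By \eqref{action} and \eqref{range}, for large $Q$,
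\[
\|G\|\le Q^{1-\varepsilon},\qquad |G(\xi_l)|\le Q^{-w-\varepsilon}.
\]
Let $F=G^{u_l}$, a nonzero element of $\cP_m(\Z)$. Let $\Phi$ and $\Omega(Q,\varepsilon)$ be those of Step 2 for the $l$th algebraic block; they do not depend on the random words. Take any $(\tau,x)\in I_{\bar u_l}\times I_{u_{l+1}}$.

Since $\den{u_l}\asymp X_l$, Lemma \ref{past} shows that the first $m+1$ coordinates of $\Phi(\tau,x)F$ have modulus $\ll Q^{-\varepsilon}$. Both $x$ and $\xi_{l+1}$ lie in $I_{u_{l+1}}$, and $\xi_l=g_{u_lv_l}(\xi_{l+1})$. So \eqref{range} gives $|g_{u_lv_l}(x)-\xi_l|\le Q^{-w-1}$. By \eqref{action} and the mean value theorem,
\[
|F(g_{v_l}(x))|\ll X_l^m|G(g_{u_lv_l}(x))|\ll X_l^mQ^{-w-\varepsilon}.
\]
Thus the last coordinate also has modulus $\ll Q^{-\varepsilon}$. For large $Q$, the event $\mathcal E(Q)$ therefore implies
\[
I_{\bar u_l}\times I_{u_{l+1}}\subset\Omega(Q,\varepsilon).
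\]
Lemma \ref{random} and \eqref{measure} give $\Prob(\mathcal E(Q))\ll Q^{-\beta\varepsilon/2}$. By the Borel--Cantelli lemma it is almost sure that, for every rational $\varepsilon\in(0,1/2)$, only finitely many of the events $\mathcal E(Q)$ occur.

Suppose now that $w_m(\xi)>w'>w$, and choose a rational $\varepsilon>0$ with $w'(1-2\varepsilon)>w+2\varepsilon$. There are $G_0\in\cP_m(\Z)$ of arbitrarily large norm with $|G_0(\xi)|\le\|G_0\|^{-w'}$. For each, let $Q$ be the least power of $2$ with $Q^{1-2\varepsilon}\ge\|G_0\|$. Then $\mathcal E(Q)$ occurs once $\|G_0\|$ is large. Hence $w_m(\xi)>w$ has probability zero.

\medskip
\noindent\textbf{Step 4}: We show that $w_n(\xi)\ge w_n$ for all $n\ge2$ whenever $\xi$ is transcendental.

Let $2\le n\le d$, and let $l\to\infty$ through the indices with $n_l=n$. Define $G_l\in\cP_n(\Z)$ by $G_l^{U_lu_l}=P_l$. By \ref{p2},
\[
X_l\le\den{U_lu_l}\le6R_lX_l=X_l^{1+o(1)}.
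\]
Moreover $\xi=g_{U_lu_l}(\eta)$ with $\eta=g_{v_l}(\xi_{l+1})\in I_{v_l}$. So \eqref{action} and \eqref{defX} give
\[
\|G_l\|\le(X_l^nh_l)^{1+o(1)},\qquad 0<|G_l(\xi)|\ll X_l^{-n}M_l=(X_l^nh_l)^{-w_n}.
\]
These values tend to zero, so infinitely many of the $G_l$ are distinct, and $w_n(\xi)\ge w_n$. For $n>d$ the inequality follows from \eqref{trivial}.

\medskip
\noindent\textbf{Bounding the Hausdorff dimension}:\\
Let $J$ be an interval of small length $r$, and define $l$ by $R_{l+1}^{-4}<r\le R_l^{-4}$. Condition on $u_1,\dots,u_{l-1}$. If $\xi\in J$, then $\xi_l$ lies in $g_{U_l}^{-1}(J\cap I_{U_l})$, which is an interval of length at most $4R_l^2r\le4r^{1/2}$. Then $I_{u_l}$ lies in the closed $X_l^{-2}$-neighbourhood of that interval. By \ref{p3} we have $X_l^{-2}\ll r^{1/(2L)}$. Lemma \ref{random} and \eqref{regular} now give
\[
\Prob(\xi\in J)\ll\big(r^{1/2}+X_l^{-2}\big)^s\ll r^{s/(2L)}.
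\]
In particular the law of $\xi$ has no atoms, so $\xi$ is almost surely transcendental. By \ref{p1} and Steps 3 and 4, this law gives full measure to the set in Theorem \ref{main}. By the mass distribution principle, that set has Hausdorff dimension at least $s/(2L)>0$.
\end{proof}

\begin{rem}\label{last}
The bound $A$ comes from the constant $\sigma$ in \eqref{bad}. That constant depends on the polynomials $S_k,T_k$ with $k\le K$, and $K$ grows with $n$ and $w_n$. An infinite exponent, or infinitely many degrees with $w_n>\max\{n,w_{n-1}\}$, would require unboundedly large $K$. The argument would then need a bound for the letters in Proposition \ref{alg}(2) which is uniform in $n$ and $K$. We do not know any family of algebraic numbers of degree at least three with such a bound.
\end{rem}

\end{document}
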